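# Private Channels, Wasted Information, and Interactive Channel Capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the rate at which two parties can simulate an alternating conversation over a noisy channel. Haeupler showed that rate $1-O(\sqrt\varepsilon)$ is achievable over the binary symmetric channel with crossover probability $\varepsilon$, and he conjectured that this is optimal. We prove this conjecture, even for schemes in which each party decides adaptively when to speak. We also show that every channel with positive transition probabilities and positive capacity loses a fraction of its Shannon capacity to interaction, even with feedback. Consequently, with a fixed order of speaking, the fraction lost on the binary symmetric channel is $\Theta(\sqrt\varepsilon)$, uniformly over $\varepsilon\in(0,1/2)$. The proofs use an inequality that accounts for information sent too early, combined for general channels with a contraction argument from the theory of local privacy.

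## 1 Introduction

A basic problem in communication is to determine the cost of protecting a conversation from noise. Shannon's theorem settles the problem when the sender knows a long message in advance. In a conversation, however, each bit depends on the reply to the previous one, so there is no long block to encode. Schulman [16] showed that a constant-factor overhead still suffices, and the best possible factor has been studied ever since; see the survey [7].

The canonical case is that of *alternating* protocols, in which the parties take turns sending single bits, simulated over the binary symmetric channel $\mathrm{BSC}(\varepsilon)$. The Shannon capacity of this channel is $1-h(\varepsilon)$, where $h$ is the binary entropy. Kol and Raz [14] achieved rate $1-O(\sqrt{h(\varepsilon)})$. They also proved a converse of the same order, but for a protocol that does not alternate. Haeupler [11] then achieved rate $1-O(\sqrt\varepsilon)$ for alternating protocols and conjectured that this is optimal. To our knowledge, the only converse available for alternating protocols has been Shannon's, whose loss of order $\varepsilon\log(1/\varepsilon)$ is far smaller.

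In this paper we approach the converse for substantial noise through local privacy. A channel $Q$ with finite alphabets is *$\alpha$-locally private* if

$$Q(r\mid s)\le e^{\alpha}\,Q(r\mid s')\qquad\text{for all inputs } s,s' \text{ and outputs } r.$$

Duchi, Jordan and Wainwright [4] showed that the divergence between two output laws of such a channel is quadratically small, and that these divergences add up along an interactive protocol. Two hypotheses viewed through a private channel therefore stay indistinguishable for a long time. They used this principle to prove minimax lower bounds for estimation.

We use the principle in Theorem 2. When the noise is substantial, the channel itself is private, so a party must either wait a long time to be sure of the last message or answer before being sure. When the noise is small, the channel is hardly private, but an efficient *scheme* has a similar effect. Its bits are nearly fair coins, so they reveal almost nothing about whether an error has occurred.

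### 1.1 Our contributions

Our first result, Theorem 1, holds for any scheme over any channel. It shows that information about a party's reply is wasted in proportion to the probability that this reply will not be called for.

Theorem 2 combines this inequality with contraction. For every $\alpha$-locally private channel of capacity $C$, it shows that alternating protocols cannot be simulated at a rate above $(1-c(\alpha))C$, where $c(\alpha)>0$. The bound holds even with noiseless feedback.

Theorem 3 is our main result. It shows that every scheme over $\mathrm{BSC}(\varepsilon)$ without feedback has rate at most $1-c\sqrt\varepsilon$, which proves Haeupler's conjecture for random noise. The cases of oblivious noise and of general $\varepsilon$ follow as corollaries. We discuss earlier work in Section 6, after stating the results precisely.

**Notation.** Entropy and information are measured in bits, and $\ln$ is the natural logarithm. We write $a\lesssim b$ if $a\le cb$ for a universal constant $c$, and $a\asymp b$ if also $b\lesssim a$. The Hellinger affinity of two laws is $\int\sqrt{dP\,dP'}$. We often use Pinsker's inequality in the form $1-h(p)\ge 2(p-\frac12)^2$.

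## 2 Background and problem formulation

Every deterministic alternating protocol of length $n$ is an instance of *pointer jumping*. Each internal node $u\in\{0,1\}^{<n}$ of the binary tree of depth $n$ carries a label $Z_u\in\{0,1\}$. Alice owns the nodes of even depth and holds their labels $X$. Bob owns the other nodes and holds their labels $Y$. Following the labels from the root gives a path $V\in\{0,1\}^n$. We write $U_k$ for its node at *level* $k$, so that $V_{k+1}=Z_{U_k}$.

A *scheme* of length $N$ runs for $N$ steps over a memoryless channel $Q$, after which both parties output a guess of $V$. Its error $\beta$ is the largest probability, over inputs, that either guess is wrong. The parties may use shared and private randomness and unlimited computation. We consider three kinds of scheme.

- **Fixed order.** The speaker at each step $t$ is specified in advance. The speaker sends $S_t$, and only the listener sees the output $R_t$.
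- **Feedback.** Both parties see every $R_t$, and the speaker at step $t$ may be any function of $R_1,\dots,R_{t-1}$.
- **Adaptive** [9], for $\mathrm{BSC}(\varepsilon)$. At each step, each party privately decides whether to send a bit or to listen. A sender hears nothing. If exactly one party sends, the other receives the bit through the channel. If both listen, they hear adversarially chosen bits.

Fixed-order schemes are special cases of both other kinds.

**Definition 1.** A rate $r$ is *achievable* if there are schemes with $n\to\infty$, $n/N\ge r$ and $\beta\to0$. The suprema of the achievable rates for the three kinds of scheme are denoted by $C_{\rm int}$, $C_{\rm fb}$ and $C_{\rm ad}$.

In all lower bounds the labels are independent and uniform. By averaging, we may then fix the parties' coins and assume that the scheme is deterministic, with average error at most $\beta$.

**From schemes to observers.** We analyze a scheme through the beliefs of a third party.

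**Definition 2.** An *observer* is a sequence of random variables $O=(O_1,\dots,O_M)$, with filtration $(\mathcal F_t)$, that has two properties:

1. $X$ and $Y$ are conditionally independent given each $\mathcal F_t$.
2. Each party's output is a function of $O$ and that party's input.

The *waste* of the observer is $W=I(X,Y;O\mid V)$.

Given $O$, the two outputs are independent, so the probability that they agree is at most the probability of Alice's most likely output. Guessing this output therefore recovers $V$ with error at most $2\beta$. By Fano's inequality,

$$H(V\mid O)\le \xi:=1+2\beta n,\qquad\text{and hence}\qquad W\le I(X,Y;O)-n+\xi. \tag{1}$$

## 3 Bounds on information sent too early

For a node $u$, let $A_u$ be the event that the labels at all of Alice's proper ancestors of $u$ point toward $u$. Define $B_u$ in the same way for Bob. The path visits $u$ exactly when both events occur. The *reach* probabilities of the two parties are

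$$a_t(u)=\mathbb P(A_u\mid\mathcal F_t),\qquad b_t(u)=\mathbb P(B_u\mid\mathcal F_t).$$

If Alice owns $u$, put

$$p_t(u)=\mathbb P(Z_u=1\mid \mathcal F_t,A_u),\qquad D_u=A_u\setminus B_u,$$

with $p_t(u)=1/2$ when $a_t(u)=0$. If Bob owns $u$, exchange the roles of the parties. Thus $p_t(u)$ depends only on the posterior of the owner's input. On the event $D_u$, the owner's labels lead to $u$ but the other party's labels do not.

**Theorem 1.** *For every observer,*

$$\sum_u\sum_{t=1}^M\mathbb E\Big[1_{D_u}\big(p_t(u)-p_{t-1}(u)\big)^2\Big]=\sum_u\mathbb E\Big[1_{D_u}\big(p_M(u)-\tfrac12\big)^2\Big]\le \frac W2. \tag{2}$$

It follows that a scheme with little waste must reveal the levels one at a time. Fix $\delta\in(0,1/3)$ and define

$$\sigma(u)=\min\{t:p_t(u)\notin(\tfrac13,\tfrac23)\},\qquad T(u)=\min\{t:p_t(u)\notin[\delta,1-\delta]\},$$

where $\min\emptyset=\infty$. Write $\sigma_k=\sigma(U_k)$ and $T_k=T(U_k)$. We call $[\sigma_k,T_k]$ the *period* of level $k$.

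**Corollary 1.** *There is a random set $\mathcal G\subseteq\{0,\dots,n-1\}$ of levels with*

$$\mathbb E\,(n-|\mathcal G|)\le 1+36W/\delta+4\xi$$

*and with the following properties.*

*(a) If $k\in\mathcal G$, then $T_k\le M$, and at time $\sigma_k$ the party that does not own $U_k$ reaches $U_k$ with probability above $1-\delta$.*

*(b) If $j<k$ lie in $\mathcal G$, then $T_j\le\sigma_k$. Equality is possible only if the posteriors of both $X$ and $Y$ change at that time.*

We prove both results in Section 7.

## 4 Interaction over locally private channels

Privacy forces each period to be long, and Corollary 1 prevents the periods from overlapping. Together these facts give a loss in rate.

**Theorem 2.** *Let $Q$ be $\alpha$-locally private with Shannon capacity $C>0$. Put $K=4(1+e^\alpha)$ and $\delta=1/(1+e^{8K})$. Then*

$$C_{\rm int}(Q)\le C_{\rm fb}(Q)\le(1-\delta/100)\,C.$$

**Remarks.** Every finite channel with positive transition probabilities is $\alpha$-locally private for some $\alpha$. The constant is very small, but it depends only on an upper bound for $\alpha$. In particular, the relative loss does not vanish as the channel becomes very noisy. The proof is in Section 8.

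## 5 Interaction over the binary symmetric channel

### 5.1 The converse for small noise

For small $\varepsilon$, the dominant cost comes from the absence of feedback.

**Theorem 3.** *There is a universal constant $c>0$ such that, for $\varepsilon\in(0,1/16]$, every fixed-order or adaptive scheme over $\mathrm{BSC}(\varepsilon)$ satisfies*

$$\max\{N-n,0\}+1+2\beta n\ \ge\ c\sqrt\varepsilon\,N. \tag{3}$$

*Consequently, $C_{\rm int}(\varepsilon)\le C_{\rm ad}(\varepsilon)\le 1-c\sqrt\varepsilon$.*

The last assertion follows from (3) by padding the scheme so that $N\ge n$ and then letting $n\to\infty$.

**Remarks.** The proof runs as follows. A scheme of rate $1-\gamma$ descends one level per step throughout most windows of length about $1/\gamma$, and its bits in such a window are nearly uniform. After a single error, each party therefore sees a typical error-free window, and the two parties descend into different subtrees. Each error wastes about $1/\gamma$ bits, which forces $\gamma\gtrsim\varepsilon/\gamma$. We treat fixed-order schemes in Section 9 and adaptive schemes in Appendix A.

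### 5.2 Matching rates

We use the following results of Haeupler [11]. For sufficiently small $\varepsilon$, alternating protocols can be simulated with vanishing error, by fixed-order schemes, at the following rates:

- rate $1-O(\sqrt\varepsilon)$ over $\mathrm{BSC}(\varepsilon)$;
- rate $1-O(\sqrt\varepsilon)$ against an oblivious adversary who flips at most an $\varepsilon$ fraction of the bits;
- rate $1-O(\sqrt{\varepsilon\log\log(1/\varepsilon)})$ against an unrestricted adversary with the same budget.

**Corollary 2.** *As $\varepsilon\to0$, both $C_{\rm int}(\varepsilon)$ and $C_{\rm ad}(\varepsilon)$ equal $1-\Theta(\sqrt\varepsilon)$. Moreover, uniformly over $\varepsilon\in(0,1/2)$,*

$$1-\frac{C_{\rm int}(\varepsilon)}{1-h(\varepsilon)}\asymp\sqrt\varepsilon .$$

*Proof.* The first assertion combines Theorem 3 with Haeupler's scheme. That scheme also gives the upper bound in the display, which is trivial when $\varepsilon$ is bounded away from zero.

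For the lower bound, choose $\varepsilon_0\le 1/16$ such that $h(\varepsilon)\le c\sqrt\varepsilon/2$ for all $\varepsilon\le\varepsilon_0$. In this range $1-c\sqrt\varepsilon\le(1-c\sqrt\varepsilon/2)(1-h(\varepsilon))$, so Theorem 3 suffices. For $\varepsilon>\varepsilon_0$ the channel is $\ln(1/\varepsilon_0)$-locally private, and Theorem 2 applies. ∎

A scheme that tolerates every pattern of $\varepsilon N$ flips also works over $\mathrm{BSC}(\varepsilon/2)$. This gives a second consequence.

**Corollary 3.** *Against an oblivious adversary who flips an $\varepsilon$ fraction of the bits, the optimal rate for alternating protocols is $1-\Theta(\sqrt\varepsilon)$. Against an unrestricted adversary it is at most $1-\Omega(\sqrt\varepsilon)$.*

## 6 Comparison to related work

**Converses for interactive coding.** The closest earlier work is that of Kol and Raz [14], who first separated interactive capacity from Shannon capacity, for small $\varepsilon$. From them we take the use of pointer jumping and the idea of charging a scheme for information about labels off the path. That idea goes back to lower bounds on rounds of communication [15]. Their hard protocol has long messages, and their bound $1-\Omega(\sqrt{h(\varepsilon)})$ cannot hold for alternating protocols, because Haeupler's scheme exceeds it.

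Efremenko, Kol, Paramonov and Saxena [6] showed that the rate is bounded away from one when the simulated protocol may have an arbitrary order of speaking. Our bounds need no irregularity in the order. The balance between the frequency of checks and the work lost to an undetected error is Haeupler's explanation of his conjecture [11]. Our contribution is to prove that every scheme is subject to this balance.

**Achievability.** Ben-Yishai, Kim, Ordentlich and Shayevitz [1] showed that a universal fraction of the Shannon capacity is achievable over binary symmetric channels. Theorem 2 shows that this fraction stays below one even as $\varepsilon\to1/2$. Rate $1-O(h(\varepsilon))$ is achievable with feedback [8], and also for protocols with long messages [12]. Theorem 3 therefore needs both the absence of feedback and frequent changes of speaker.

**Techniques.** Lemma 1 follows the proof of the contraction inequality in [4, Theorem 1], with the bound expressed through capacity. Bounding the drift of log-odds by a divergence is classical in coding with feedback [3]. Lemma 3 is a standard stopping argument for Hellinger processes [13]. The device used in Appendix A to avoid a logarithmic loss is the buzzer protocol for AND of Braverman, Garg, Pankratov and Weinstein [2]. Lower bounds for noisy communication among many parties [5, 10] concern a different effect, an overhead that grows with the number of parties.

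## 7 Proof of Theorem 1 and related results

### 7.1 Proof of Theorem 1

Let $\kappa(p)=1-h(p)$. By conditional independence, $p_M(u)$ is also the posterior probability that $Z_u=1$ given that the path visits $u$. The chain rule for $H(V\mid O)$ therefore gives

$$I(V;O)=\mathbb E\sum_u a_M(u)\,b_M(u)\,\kappa(p_M(u)). \tag{4}$$

Now let $\mu$ be any law of $X$, and order Alice's nodes by depth. The event $A_u$ is determined by the labels that precede $u$. Hence

$$D_{\rm kl}(\mu\,\|\,\text{uniform})=\sum_u\big(1-H_\mu(Z_u\mid\text{earlier labels})\big)\ge\sum_u\big(1-H_\mu(Z_u\mid 1_{A_u})\big)\ge\sum_u\mu(A_u)\,\kappa\big(\mu(Z_u=1\mid A_u)\big).$$

The same bound holds for Bob. Since the posterior of $(X,Y)$ is a product, $I(X,Y;O)$ is the expected sum of the two posterior divergences. Subtracting (4), we obtain

$$W\ \ge\ \mathbb E\sum_u\mathbb P(D_u\mid\mathcal F_M)\,\kappa(p_M(u))\ \ge\ 2\sum_u\mathbb E\big[1_{D_u}(p_M(u)-\tfrac12)^2\big].$$

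Finally, conditional independence shows that $p_t(u)=\mathbb P(Z_u=1\mid\mathcal F_t,D_u)$ on $D_u$. So under $\mathbb P(\cdot\mid D_u)$, the process $p_t(u)$ is a martingale started at $1/2$. Its increments are orthogonal, which gives the equality in (2). ∎

### 7.2 Proof of Corollary 1

Call level $k$ *timely* if $\sigma_k\le M$ and the non-owner's reach of $U_k$ at time $\sigma_k$ exceeds $1-\delta$.

By Theorem 1 and the maximal inequality for the martingale above,

$$\sum_u\mathbb P\big(D_u,\ \sigma(u)\le M\big)\le 36\cdot\frac W2=18W.$$

Suppose that Alice owns $u$, and that at time $\sigma(u)\le M$ the reaches of $u$ are $a$ and $b\le1-\delta$. The conditional probability that the path visits $u$ is then $ab\le a(1-b)/\delta$, and $a(1-b)$ is the conditional probability of $D_u$. Bob's nodes are symmetric. Thus the expected number of untimely levels with $\sigma_k\le M$ is at most $18W/\delta$.

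A level with $\sigma_k=\infty$ has $h(p_M(U_k))\ge1/2$. Since $H(V\mid O)=\sum_k\mathbb E\,h(p_M(U_k))$, the expected number of such levels is at most $2\xi$.

Let $\mathcal G$ be the set of $k\le n-2$ such that both $k$ and $k+1$ are timely. The bound on its size follows.

A party's reach of a node is the product of the conditional probabilities that its labels at the ancestors point toward that node. Therefore

$$k\text{ timely},\quad j<k,\quad k-j\text{ odd}\quad\Longrightarrow\quad T_j\le\sigma_k. \tag{5}$$

For $k\in\mathcal G$ this gives $T_k\le\sigma_{k+1}\le M$, which proves (a).

Now let $j<k$ lie in $\mathcal G$. If $k-j$ is odd, (5) gives $T_j\le\sigma_k$ directly. If $k-j$ is even, it gives $T_j\le\sigma_{j+1}\le T_{j+1}\le\sigma_k$. In either case, equality means that the values of $p$ at two nodes with different owners change at the same time. This proves (b). ∎

## 8 Proof of Theorem 2

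We begin with the contraction inequality.

**Lemma 1.** *Let $P$ and $P'$ be mixtures of the rows of $Q$, and let $\ell=\ln(P/P')$. Then*

$$|\ell|\le\alpha,\qquad 0\le\mathbb E_P\,\ell\le KC,\qquad \mathbb E_P\,\ell^2\le K^2C/4.$$

*Proof.* The first claim is immediate from privacy. Put $J=\sum_r(P-P')^2/(P+P')$. Choose between $P$ and $P'$ with a fair coin. The information between the coin and the output is at most $C$, and by Pinsker's inequality it is at least $J/4$. Since $|\ell|\le|P-P'|/\min\{P,P'\}$, we have

$$\mathbb E_P\,\ell\le\sum_r(P-P')\,\ell\le(1+e^\alpha)J\le KC.$$

The same bound on $|\ell|$ gives $P\ell^2\le e^\alpha(P-P')\ell$. The last claim follows because $e^\alpha\le K/4$. ∎

Consider a feedback scheme and take $O_t=R_t$. The likelihood of each $R_t$ given the past depends only on the speaker's input, so $O$ is an observer. Each step carries at most $C$ bits, so (1) gives $W\le NC-n+\xi$.

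Fix a level $k$. Let $\Lambda_t$ be the natural log-odds of the true value of $V_{k+1}$ given $\mathcal F_t$ and $U_k$, held constant after time $N$. Conditionally on $U_{k+1}$ and the past, each increment of $\Lambda$ is distributed as $\ell$ under $P$, for some pair $P,P'$ as in Lemma 1.

At time $\sigma_k$ we have $|\Lambda|\le\ln2+\alpha\le K$. During the next $\lfloor4/C\rfloor$ steps, the total drift lies in $[0,4K]$, and the martingale part has variance at most $K^2$. By the maximal inequality, $|\Lambda|$ stays at most $8K$ during these steps, except with probability at most $1/9$. Since $\ln\frac{1-\delta}\delta=8K$, we conclude that

$$\mathbb P\big(T_k\le N,\ T_k-\sigma_k\le4/C\big)\le1/9.$$

By Corollary 1, $\sum_{k\in\mathcal G}(T_k-\sigma_k)\le N$. Taking expectations gives

$$NC\ \ge\ 4\Big(\frac{8n}9-1-\frac{36W}\delta-4\xi\Big).$$

Suppose that $NC\le(1+\gamma)n$, with $\gamma\in[0,1]$, along a sequence with $n\to\infty$ and $\beta\to0$. Then $W\le\gamma n+o(n)$, so $2\ge4(8/9-36\gamma/\delta)$. Hence $\gamma>\delta/93$. Every achievable rate is therefore at most $C/(1+\delta/93)\le(1-\delta/100)C$. ∎

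## 9 Proof of Theorem 3

Here we treat fixed-order schemes. Let $\Delta$ denote the left side of (3), so that $1\le\xi\le\Delta$.

Take $O_t=(S_t,R_t)$. The posterior of each input is uniform on the inputs consistent with that party's own *view*, meaning the bits it has sent and received. So $O$ is an observer, and each step changes only the speaker's posterior.

Let $\theta_t=2\,\mathbb P(S_t=1\mid\mathcal F_{t-1})-1$ be the bias of the next bit. The noise is independent of the inputs, so

$$I(X,Y;O)=\sum_tH(S_t\mid\mathcal F_{t-1})\le N-\tfrac12\sum_t\mathbb E\,\theta_t^2.$$

Together with (1), this gives

$$W+\sum_t\mathbb E\,\theta_t^2\lesssim\Delta. \tag{6}$$

### 9.1 Most steps descend one level

Say that time $t$ is *sharp at* an internal node $u$ if

$$a_t(u)>0.9,\qquad b_t(u)>0.9,\qquad p_t(u)\in(\tfrac14,\tfrac34).$$

There is at most one such node. Indeed, two nodes that are each visited with probability above $0.81$ lie on a common path, while a proper descendant of $u$ is visited with probability below $3/4$.

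Step $t$ is *clean* if time $t-1$ is sharp at a node $u$ and time $t$ is sharp at a child of $u$. In a clean step $p(u)$ moves by more than $0.15$, so the speaker owns $u$.

**Lemma 2.** *The expected number of steps that are not clean is $O(\Delta)$.*

*Proof.* Apply Corollary 1 with $\delta=0.01$. By (6), $\mathbb E(n-|\mathcal G|)\lesssim\Delta$. By part (b), the map $k\mapsto\sigma_k$ is strictly increasing on $\mathcal G$.

This map misses $N-|\mathcal G|$ steps. Among pairs of successive members of $\mathcal G$, at most $n-|\mathcal G|$ are not adjacent, and at most $N-|\mathcal G|$ have images that are not adjacent. So, in expectation, all but $O(\Delta)$ steps $t$ satisfy

$$(\sigma_{k-1},\sigma_k,\sigma_{k+1})=(t-1,t,t+1)\qquad\text{for some } k \text{ with } k-1,k,k+1\in\mathcal G.$$

We claim that every such step is clean. Say Alice owns $U_k$, so that she speaks at step $t$. By part (a),

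$$a_{t-1}(U_k)=a_{t-1}(U_{k-1})>0.99,\qquad b_{t-1}(U_k)=b_t(U_k)>0.99.$$

Since $\sigma_k=t$, we also have $p_{t-1}(U_k)\in(\frac13,\frac23)$. Thus time $t-1$ is sharp at $U_k$. The same argument shows that time $t$ is sharp at $U_{k+1}$. ∎

### 9.2 An error goes unnoticed

We add up small divergences along the interaction by means of the following lemma.

**Lemma 3.** *Let $P$ and $P'$ be laws of a sequence $\omega_1,\dots,\omega_L$. Suppose that their conditional laws for $\omega_i$ given $\omega_{<i}$ have affinity at least $1-d_i(\omega_{<i})$, where $d_i\ge0$. If $P(\sum_id_i>\eta)\le\eta$ for some $\eta\in(0,1)$, then $\|P-P'\|_{\rm TV}\le4\sqrt\eta$.*

*Proof.* Let $\nu$ be the first $i$ with $d_1+\dots+d_i>\eta$. Let $P''$ follow the conditional laws of $P'$ before $\nu$, and those of $P$ from $\nu$ on. Backward induction, using $(1-x)(1-y)\ge1-x-y$, shows that $P$ and $P''$ have affinity at least $1-\eta$. Hence $\|P-P''\|_{\rm TV}\le\sqrt{2\eta}$. Since $P'$ and $P''$ agree before $\nu$,

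$$\|P'-P''\|_{\rm TV}\le P''(\nu\le L)\le\eta+\sqrt{2\eta}.$$

The triangle inequality completes the proof. ∎

Let $L$ be the least even integer with $L\ge\varepsilon^{-1/2}$. Then $L\asymp\varepsilon^{-1/2}$ and $(1-\varepsilon)^L\ge1/2$. If $N<L$, then (3) holds because $\Delta\ge1$. Otherwise, divide the steps into $\lfloor N/L\rfloor\ge N/(2L)$ windows of length $L$.

Fix a window and the history before it, and number its times $0,\dots,L$. We compare four laws of the string $\omega\in\{0,1\}^L$ sent during the window.

- Under $P_0$, the parties interact with no channel errors.
- Under $P_A$, Bob is replaced by a dummy who sends fair coins.
- Under $P_B$, Alice is replaced by such a dummy.
- Under $P_*$, both are replaced, so $\omega$ is uniform.

Let $f=dP_A/dP_*$ and $g=dP_B/dP_*$. The inputs are conditionally independent, so $dP_0/dP_*=fg$.

Write $\omega^j$ for $\omega$ with bit $j$ flipped. If the only error in the window occurs at step $j$, and Alice speaks at that step, then her view is $\omega$ and Bob's view is $\omega^j$. The sent string then has density

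$$f(\omega)\,g(\omega^j) \tag{7}$$

with respect to $P_*$. If Bob speaks at step $j$, the roles are exchanged. This is where we use the absence of feedback.

Let $\mathcal C$ be the set of strings whose error-free run has positive probability and consists of $L$ clean steps. At each step, the conditional law of the next bit under $P_A$, $P_B$ or $P_*$ is either that of $P_0$ or uniform. So Lemma 3 applies to $P_0$ and each of these laws, with $d_i=\theta_i^2$ computed along the error-free run.

Set $\eta=160^{-2}$, and call the history *favorable* if

$$P_0(\mathcal C^c)\le\eta\qquad\text{and}\qquad P_0\Big(\sum_id_i>\eta\Big)\le\eta.$$

Each window is error-free with probability at least $1/2$, independently of its history and of the inputs. Therefore Markov's inequality, Lemma 2 and (6) give

$$\mathbb E\,\#\{\text{windows with unfavorable history}\}\lesssim\Delta. \tag{8}$$

**Lemma 4.** *Given a favorable history and a single error at step $j$, both $\omega$ and $\omega^j$ lie in $\mathcal C$ with probability at least $1/8$.*

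*Proof.* By Lemma 3, each of $P_A$, $P_B$ and $P_*$ is within $1/40$ of $P_0$ in total variation. Thus $P_*(\mathcal C^c)\le1/20$, and

$$P_*(f<\tfrac12)\le2\,\|P_A-P_*\|_{\rm TV}\le1/10.$$

The same bound holds for $g$. So the set $\mathcal C'=\mathcal C\cap\{f\ge\frac12,\ g\ge\frac12\}$ has $P_*$-probability at least $3/4$.

Flipping bit $j$ preserves $P_*$, so both $\omega$ and $\omega^j$ lie in $\mathcal C'$ with $P_*$-probability at least $1/2$. On this event the density (7) is at least $1/4$. ∎

### 9.3 An unnoticed error is expensive

Suppose that the only error in a window occurs at a step $j\le L/2$, and that $\omega,\omega^j\in\mathcal C$. By symmetry, assume that Alice speaks at step $j$.

Let $u_0,\dots,u_L$ be the nodes at which the error-free run $\omega$ is sharp, and let $u'_0,\dots,u'_L$ be those for $\omega^j$. Each sequence is a descending path. The two runs agree before step $j$, so $u_{j-1}=u'_{j-1}$, and Alice owns this node.

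We claim that $u_j\ne u'_j$. Otherwise, Alice's reach of this child would exceed $0.9$ after either value of her bit. It would then also exceed $0.9$ before the bit, contradicting sharpness at $u_{j-1}$.

In the actual run, the posterior of $X$ evolves as in the error-free run $\omega$, and the posterior of $Y$ evolves as in $\omega^j$. Consider the indices $i=j,j+2,\dots$ with $i\le L-1$. There are at least $L/4$ of them, and Bob owns each $u'_i$. Because $\omega^j$ is clean,

$$b_{i+1}(u'_i)>0.9\qquad\text{and}\qquad|p_{i+1}(u'_i)-p_i(u'_i)|>0.15.$$

Because $\omega$ is clean, $a_{i+1}(u_{i+1})>0.9$. The events $A_{u_{i+1}}$ and $A_{u'_i}$ prescribe opposite labels at $u_{j-1}$, so $a_{i+1}(u'_i)<0.1$. Consequently,

$$\mathbb P(D_{u'_i}\mid\mathcal F_{i+1})\,\big(p_{i+1}(u'_i)-p_i(u'_i)\big)^2>0.81\cdot(0.15)^2.$$

Each of the $L/2$ single-error patterns considered has probability at least $\varepsilon/2$. Summing over these patterns and over the windows, Theorem 1 and Lemma 4 give

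$$\Delta\ \gtrsim\ W\ \gtrsim\ \varepsilon L^2\cdot\mathbb E\,\#\{\text{windows with favorable history}\}.$$

If this expectation is at least $N/(4L)$, then $\Delta\gtrsim\varepsilon LN$. Otherwise (8) gives $\Delta\gtrsim N/L$. In both cases $\Delta\gtrsim\sqrt\varepsilon\,N$. ∎

## 10 Conclusions

We have determined, up to a constant factor, the share of the Shannon capacity that an alternating conversation loses on the binary symmetric channel. At every noise level, the loss arises because a party must act before it can tell two hypotheses apart. When the noise is substantial, the contraction principle of local privacy measures how long that uncertainty lasts.

Several questions remain. Our constants are far from optimal, and we do not know whether $(1-C_{\rm int}(\varepsilon))/\sqrt\varepsilon$ has a limit as $\varepsilon\to0$. Against an unrestricted adversary, a factor of $\sqrt{\log\log(1/\varepsilon)}$ separates our converse from Haeupler's scheme. Finally, Theorem 2 allows the order of speaking to depend on feedback, but it does not cover private decisions to speak.

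## Appendix A: Proof of Theorem 3 for adaptive schemes

We keep $\Delta$ and $L$ as in Section 9. When both parties listen, we let one of them hear a uniform bit and the other hear that bit through $\mathrm{BSC}(\varepsilon)$. This is a permitted choice for the adversary, and its law is symmetric in the two parties.

### A.1 Few steps are lost

Since $H(V\mid Y)=\lceil n/2\rceil$, Fano's inequality gives

$$I(X;\text{Bob's view}\mid Y)\ge\lceil n/2\rceil-\xi.$$

Each step adds at most $\mathbb P(\text{Bob listens})-\mathbb P(\text{both listen})$ to the left side, because he hears a fresh uniform bit when both listen. Adding the analogous bound for Alice yields

$$\sum_t\mathbb P(\text{step } t\text{ does not have exactly one sender})\le N-n+2\xi\le2\Delta. \tag{9}$$

### A.2 The observer

Step $t$ is now observed in two parts: a *side message* at time $t-\frac12$, and a *main message* at time $t$.

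A party's *default* is whichever of sending and listening is more likely given $\mathcal F_{t-1}$, with ties broken toward sending. The default depends only on the posterior of that party's input. Let $\phi,\psi\le1/2$ be the conditional probabilities that the two parties deviate from their defaults. Call the step *regular* if the defaults differ.

Let $e_t$ be the conditional probability that the step does not have exactly one sender. By conditional independence, $e_t\ge(\phi+\psi)/2$ in a regular step, and $e_t\ge1/2$ otherwise. By (9), $\sum_t\mathbb E\,e_t\le2\Delta$.

The messages are defined as follows.

- If the step is irregular, or if both parties deviate, the side message reveals both actions and all bits sent or heard. The main message is empty.
- Otherwise, each party that does not deviate is assigned an independent uniform time in $[0,1]$. The side message reveals the earliest time $\zeta$ and the party to which it belongs, called the *winner*. The main message is $(S_t,R_t)$. Here $S_t$ is the bit that the default sender sends, or the uniform bit that it hears if it deviates. The bit $R_t$ is the output of the channel on input $S_t$, and the other party hears it if that party listens.

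Each party's view is determined by its input and these messages. The likelihood of each message is a function of $X$ times a function of $Y$; the factors are written out in A.4. So this is an observer, and a main message changes at most one posterior.

Let $\rho$ be the law of the side message when nobody deviates. It has density $1-\zeta$ for each choice of winner. When exactly one party deviates, the side message has divergence

$$-\int_0^1\log_2(1-\zeta)\,d\zeta=\log_2e$$

from $\rho$. Hence, in a regular step, the side message carries at most

$$h(\phi\psi)+\phi\psi+(\phi+\psi)\log_2e\ \lesssim\ \phi+\psi$$

bits about $(X,Y)$, where we used $h(x)\le2\sqrt x$. In an irregular step it carries at most $\log_29$ bits. The total information in the side messages is therefore $O(\Delta)$.

Let $\theta_t$ be the bias of $S_t$ given $\mathcal F_{t-1/2}$, or zero if the main message is empty. Then (6) holds as before.

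### A.3 Clean steps

Now call step $t$ *clean* if its main message is nonempty, times $t-1$ and $t-\frac12$ are both sharp at one node, and time $t$ is sharp at a child of that node. We verify Lemma 2 for this definition.

Pinsker's inequality and the chain rule over levels give

$$\sum_t\sum_k\mathbb E\big(p_{t-1/2}(U_k)-p_{t-1}(U_k)\big)^2\le\frac12\sum_tI(V;O_{t-1/2}\mid\mathcal F_{t-1})\lesssim\Delta. \tag{10}$$

Call a step *rough* if any of the following holds:

- its main message is empty;
- its side message moves either posterior by more than $0.01$ in total variation;
- its side message moves some $p(U_k)$ by more than $0.01$.

The expected number of rough steps is $O(\Delta)$. For the first condition this follows from (9). For the second it follows from Pinsker's inequality and the bound on side information, and for the third from (10).

Apply Corollary 1 with $\delta=0.01$. If the period of a level $k\in\mathcal G$ contains no integer time, then $p(U_k)$ jumps by more than $0.3$ in a single side message. By (10), there are $O(\Delta)$ such levels in expectation, and we discard them.

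For each remaining level, let $t_k$ be the first integer time in its period. By part (b), no two periods share an integer time, so $k\mapsto t_k$ is strictly increasing. We count as in Lemma 2. In expectation, all but $O(\Delta)$ steps $t$ have the following property for some $k$:

$$(t_{k-1},t_k,t_{k+1},t_{k+2})=(t-1,t,t+1,t+2),\qquad\text{and none of these four steps is rough.}$$

Fix such a step $t$. For $i\in\{k-1,k,k+1\}$, the period of level $i$ lies in $[t_i-\frac12,t_i+\frac12]$. The side messages move $p(U_i)$ too little to complete this period, so the owner of $U_i$ is the default sender at step $t_i$. By part (a), the other party's reach of $U_i$ exceeds $0.99$ at times $t_i-\frac12$ and $t_i$.

Now take $i\in\{k,k+1\}$, and apply the last statement to levels $i-1$ and $i$. Both reaches of $U_i$ then exceed $0.98$ at times $t_i-1$ and $t_i-\frac12$. At these times $p(U_i)$ is within $0.01$ of $(\frac13,\frac23)$. So both times are sharp at $U_i$, and step $t$ is clean.

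### A.4 Windows

Fix a window whose history is sharp at some node; any other history is unfavorable. In a clean run the default senders alternate, beginning with the owner of that node. Call this order the *pattern*.

The string $\omega$ now records the side message and the bit $S_t$ at each step, and $\omega^j$ flips only the bit at step $j$. As before, $\mathcal C$ is the set of strings whose error-free run is clean throughout. Define $P_A$, $P_B$ and $P_*$ using dummies who follow the pattern and send fair coins, with deviations measured against the pattern.

Relative to $P_*$, each party contributes the following factors at each step.

- If it is the winner, it contributes $1$ when it does not deviate and $0$ when it does.
- If it is not the winner, it contributes $1$ when it does not deviate and $1/(1-\zeta)$ when it does.
- If the pattern has it send, it contributes a further factor. This is $2\cdot1\{\text{its bit equals }S_t\}$ when it sends, and $1$ when it listens.

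Averaging the product of Alice's factors over $X$ gives $f=dP_A/dP_*$, and likewise we obtain $g$ for Bob. On $\mathcal C$, the law $P_0$ has density $fg$.

Each party's posterior and default depend only on its own factors. So if $\omega,\omega^j\in\mathcal C$, the defaults also follow the pattern in the run with a single error at step $j$. In that run the density is (7), and the two posteriors evolve as described in Section 9.3.

It remains to choose $d_i$ in Lemma 3. Suppose that the earlier steps of the window are clean and that the current defaults follow the pattern. Under each of the four laws, the next side message is then within $\phi+\psi\le2e_i$ of $\rho$ in total variation. Given a side message other than a double deviation, the next bit is either distributed as under $P_0$ or uniform. By the triangle inequality for Hellinger distance, we may take

$$d_i=c_0\big(e_i+\mathbb E[\theta_i^2\mid\mathcal F_{i-1}]\big)$$

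for a universal constant $c_0$. In all other cases we take $d_i=1$; these cases do not occur on $\mathcal C$.

With this choice, (6), (9) and A.3 imply (8). Lemma 4 and Section 9.3 now apply unchanged, with sharpness just before the bit at step $j$ read at time $j-\frac12$. This proves (3) for adaptive schemes. ∎
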